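# Identification and estimation of slopes in fixed effects probit models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a probit model with one unrestricted effect per group, bounded covariates and a fixed group size $l$, the slope is usually treated as only partially identified. We show that this depends on $l$. If the covariates are continuously distributed on a cube, then the slope, including its scale, is point identified when $l\ge 6$, and in general it is not when $l\le5$. Our estimating equations are polynomials in the responses of a group, combined so that the group effect cancels. They lead to explicit estimators. For large fixed $l$, the minimax risk based on $n$ groups lies between multiples of $n^{-1/2+4^{-l}/10}$ and $n^{-1/2+\delta_l}$, where $\delta_l$ tends to zero exponentially fast.

## 1. Introduction

Binary responses observed in many small groups are commonly modelled by a linear index plus a group effect, which may depend on the covariates in an arbitrary way. For logistic errors, conditioning removes the effect; see Rasch [17]. Chamberlain [5] proved that with two observations per group and bounded covariates, among them a time dummy, identification can fail for every other error distribution. Johnson [14] and Bonhomme [2] related the problem to the existence of moment conditions that are free of the effect. Davezies, D'Haultfœuille and Mugnier [8] obtained such conditions for larger groups when the odds are a finite sum of exponentials. They asked whether these are the only distributions for which point identification can be achieved.

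The normal distribution is not in that family. Manski's approach [15] recovers the direction of the probit slope, but not its scale, which determines how far a change in the covariates moves a given response probability. For fixed group sizes, the literature has turned to identified sets, as in Chernozhukov et al. [6] and Botosaru, Loh and Muris [3], or to approximate moment conditions, as in Dhaene and Weidner [9] and, for average effects, Beyhum et al. [1]. Bias corrections such as those of Hahn and Newey [11] need growing groups. We are not aware of an earlier proof of point identification, or of a consistent estimator, for the full probit slope with bounded covariates and a fixed group size.

Our starting point is the method of Wu, Stute and Zhu [18] for linear mixed models, which builds on Cox and Hall [7]. Given the group effect, a product of distinct observations has the product of their means as its mean. Those authors solve linear equations for a combination of such products in which the unwanted terms cancel, and they show that the choice of combination governs the accuracy. We apply this to differences of binary responses with nearly equal covariates. Localizing at nearly equal covariates is a known device; see Honoré and Kyriazidou [13], Graham and Powell [10] and Hoderlein and White [12]. Here it gives access to the differential equation of the normal density, which fixes the scale.

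The paper is arranged in this way:

- Section 2.1 introduces the model and the identity behind our equations.
- Sections 2.2 and 2.3 show that six observations per group identify the slope and that five do not. The first result answers the question of [8] in the negative.
- Section 3.1 studies an estimator based on six observations. It converges at a polynomial rate and is asymptotically normal when undersmoothed.
- Section 3.2 combines exponentially many products and reaches a nearly parametric rate. Section 3.3 shows that an exponentially small loss in the exponent is unavoidable.
- The proofs are collected in the Appendix.

## 2. Identification of the slope

### 2.1. Motivation and first results

We observe $(x_{ij},y_{ij})$, $1\le i\le n$, $1\le j\le l$, where $x_{ij}\in[-1,1]^p$ and
$$y_{ij}=1\{x_{ij}'\beta+b_i\ge\varepsilon_{ij}\}.\tag{2.1}$$
The groups are i.i.d. The $\varepsilon_{ij}$ are independent standard normal variables, independent of the covariates and the effects. We write $\Phi$ and $\phi$ for their distribution function and density. For a generic group we drop $i$, put $x=(x_1,\dots,x_l)$, and let $G(\cdot|x)$ be the unknown conditional law of $b$.

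Fix $M\ge2$. The true parameters belong to
$$\mathcal B=\{\beta:|\beta|\le M,\ |\beta_1|\ge 1/M\},\qquad \mathcal G=\{G: G([-M,M]\,|\,x)\ge 1/M\text{ for all }x\}.$$
No smoothness in $x$ and no moments of $b$ are assumed. We call $\beta$ *identified* if every pair $(\tilde\beta,\tilde G)$ producing the same law of $(x,y)$, whether or not it lies in $\mathcal B\times\mathcal G$, has $\tilde\beta=\beta$. Our leading design condition is
$$x\text{ has a density bounded away from }0\text{ and }\infty\text{ on }[-1,1]^{pl}.\tag{2.2}$$
Unless stated otherwise, positive constants $c,C$ depend only on $p$, $l$, $M$ and the law of $x$.

A polynomial is *multi-affine* if it has degree at most one in each variable. The responses are independent given $(x,b)$, which proves the following lemma.

**Lemma 2.1.** *If $f$ is multi-affine, with coefficients that may depend on $x$, then*
$$\mathbb E[f(y_1,\dots,y_l)\mid x,b]=f\big(\Phi(x_1'\beta+b),\dots,\Phi(x_l'\beta+b)\big).$$

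For values $F_j$ at distinct nodes $s_j$, the divided difference over an index set $S$ is
$$F[S]=\sum_{j\in S}\frac{F_j}{\prod_{m\in S\setminus\{j\}}(s_j-s_m)}.\tag{2.3}$$
Divided differences of responses at close nodes are nearly unbiased for derivatives of $\Phi$. By Lemma 2.1, those over disjoint sets may be multiplied. Now $\phi'(z)=-z\phi(z)$ gives
$$\phi'(z_1)\phi(z_2)-\phi(z_1)\phi'(z_2)=(z_2-z_1)\,\phi(z_1)\phi(z_2).\tag{2.4}$$
If $z_1$ and $z_2$ are two indices of the same group, then $b$ cancels from $z_2-z_1$. Estimating $\phi'$ at two places takes six observations.

### 2.2. Groups of six observations

Write $x_j=(s_j,\tilde x_j)$, with $s_j$ the first coordinate, and take the $s_j$ as nodes. Let $A=\{1,2,3\}$ and $B=\{4,5,6\}$. For $0<h\le1$, let $\mathcal E_h$ be the event that
$$h\le|s_j-s_m|\le3h\quad\text{and}\quad|\tilde x_j-\tilde x_m|\le h^4$$
whenever $j\ne m$ lie in the same triple. On $\mathcal E_h$, put
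$$P_A=\tfrac13\big(y[12]+y[13]+y[23]\big),\qquad Q_A=2\,y[123],$$
and define $P_B,Q_B$ likewise. With $\bar x_A,\bar x_B$ the averages over the triples, set
$$U=P_AP_B,\qquad V=Q_AP_B-P_AQ_B,\qquad d=\bar x_B-\bar x_A,\qquad\gamma=\beta_1\beta.$$

**Lemma 2.2.** *Let $\beta\in\mathbb R^p$, $z_A=\bar x_A'\beta+b$ and $z_B=\bar x_B'\beta+b$. Uniformly in $x\in\mathcal E_h$, $b\in\mathbb R$ and bounded $\beta$,*
$$\mathbb E[P_A|x,b]=\beta_1\phi(z_A)+O(h^2),\qquad \mathbb E[U|x,b]=\beta_1^2\phi(z_A)\phi(z_B)+O(h^2)$$
*and*
$$\mathbb E[V-U\,d'\gamma\mid x,b]=O(h^2).\tag{2.5}$$

Equation (2.5) is linear in $\gamma$. To solve it we need, for all small $h$,
$$\pi_h:=\mathbb P(\mathcal E_h)>0\quad\text{and}\quad\mathbb E[dd'\mid\mathcal E_h]\succeq cI.\tag{2.6}$$

**Theorem 2.1.** *Let $l\ge6$ and assume (2.6). Then $\beta$ is identified at every $(\beta,G)\in\mathcal B\times\mathcal G$. Condition (2.2) implies (2.6), with $\pi_h\asymp h^{16p-12}$.*

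**Remark 2.1.** Condition (2.6) allows all covariates except the first to be discrete. Also, if the direction of $\beta$ is identified by other means, such as [15], the theorem may be applied with a single covariate proportional to $x_j'\beta$. Time dummies are then allowed, provided that this covariate satisfies (2.6).

### 2.3. Groups of at most five observations

No other equation can make do with fewer observations, whatever the bounded design.

**Theorem 2.2.** *Let $l\le5$, and let the law of $x$ on $[-1,1]^{pl}$ and the slope $\beta$ be arbitrary. Suppose that, for some $\tau>0$ and some nondegenerate compact interval $J$, every $G(\cdot|x)$ dominates $\tau$ times Lebesgue measure on $J$. Then for each $\theta$ in a neighborhood of $1$ there is a kernel $G_\theta$ such that $(\theta\beta,G_\theta)$ and $(\beta,G)$ produce the same law of $(x,y)$. The kernels $G_\theta$ and $G$ agree outside $J$.*

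If $G\in\mathcal G$ and $J\subset[-M,M]$, then $G_\theta\in\mathcal G$. Hence, under (2.2), **the slope is identified throughout $\mathcal B\times\mathcal G$ if and only if $l\ge6$.**

**Remark 2.2.** Compensating a change of $\beta$ by a perturbation of $G$ is the method of [5, 14]. The difficulty here is to keep the perturbation small as the indices $x_j'\beta$ coalesce, and this is what becomes impossible at $l=6$. If the indices stay a fixed distance apart, our proof applies to every $l$. So some closeness condition is needed in Theorem 2.1.

## 3. Estimation of the slope

### 3.1. First step estimation

The sample analog of (2.5) is
$$\hat\gamma=\Big(\sum_{i:\,x_i\in\mathcal E_h}U_id_id_i'\Big)^{-1}\sum_{i:\,x_i\in\mathcal E_h}V_id_i,$$
with $\hat\gamma=0$ if the matrix is singular. We estimate the sign of $\beta_1$ by the sign of $\sum_{x_i\in\mathcal E_h}P_{A,i}$, counting zero as positive. Among the points of $\mathcal B$ whose first coordinate has this sign, let $\hat\beta$ be one for which $\hat\beta_1\hat\beta$ is closest to $\hat\gamma$. Put
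$$H_h=\mathbb E[Udd'\mid\mathcal E_h],\qquad\Omega_h=\mathbb E[(V-Ud'\gamma)^2dd'\mid\mathcal E_h].$$

**Theorem 3.1.** *Let $l\ge6$ and assume (2.6). For all small $h$,*
$$\sup_{\mathcal B\times\mathcal G}\mathbb E|\hat\beta-\beta|^2\le C\Big(h^4+\frac1{n\pi_hh^6}\Big).\tag{3.1}$$
*If $h\to0$, $n\pi_hh^6\to\infty$ and $n\pi_hh^{10}\to0$, then, in distribution,*
$$(n\pi_h)^{1/2}\,\Omega_h^{-1/2}H_h(\hat\gamma-\gamma)\to\mathcal N_p(0,I).\tag{3.2}$$

Under (2.2), the choice $h=n^{-1/(16p-2)}$ in (3.1) gives the rate $n^{-1/(8p-1)}$. For one covariate this is $n^{-1/7}$.

### 3.2. Estimation at a nearly parametric rate

A larger group offers exponentially many products, and we use them to cancel exponentially many terms of the bias. Let $D=p(p+3)/2$ and $\kappa=2(p+1)D$, suppose that $l\ge2\kappa$, and put
$$r=\lfloor l/\kappa\rfloor,\qquad q=2^r,\qquad k=Dr,\qquad l_0=2(p+1)k\le l.$$
Label the first $l_0$ observations by triples $(\mu,\epsilon,\nu)$ with $1\le\mu\le k$, $\epsilon=\pm1$ and $0\le\nu\le p$. For each selection $\sigma=(\epsilon_\mu,\nu_\mu)_{\mu\le k}$ with all $\nu_\mu\ge1$, define
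$$Y_\sigma=\prod_{\mu=1}^k\big(y_{(\mu,\epsilon_\mu,\nu_\mu)}-y_{(\mu,\epsilon_\mu,0)}\big).$$

Let $\mathbb V$ be the $D$-dimensional space of pairs $\xi=(w,\Lambda)$, with $w\in\mathbb R^p$ and $\Lambda$ a symmetric $p\times p$ matrix, under the entrywise inner product. For $a\in\mathbb R^p$, put $\psi(a)=(a,aa')$. Suppose that $x_j=x^*+ht_j$ for $j\le l_0$, and let $z=x^{*\prime}\beta+b$. Since $\phi(z+v)=\phi(z)e^{-zv-v^2/2}$,
$$\mathbb E[y_j-y_m|x,b]=h\phi(z)\,(t_j-t_m)'\beta\int_0^1e^{\langle\xi,\,\psi(\lambda t_j+(1-\lambda)t_m)\rangle}\,d\lambda,\tag{3.3}$$
where
$$\xi=\big(-zh\beta,\ -h^2\beta\beta'/2\big).\tag{3.4}$$
Lemma 2.1 then gives
$$\mathbb E[Y_\sigma|x,b]=h^k\phi(z)^kK_\sigma(t;\beta,\xi),\tag{3.5}$$
where $K_\sigma$ is the product of the $k$ corresponding expressions that follow $h\phi(z)$ in (3.3).

Now regard $\beta$ and $\xi$ as unrelated variables. Let $\mathcal P$ be the space of polynomials in $(\beta,\xi)$ that are homogeneous of degree $k$ in $\beta$ and have degree less than $q$ in $\xi$. Let $T_\sigma(t)\in\mathcal P$ be the Taylor polynomial of $K_\sigma$ at $\xi=0$.

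**Lemma 3.1.** *There are a configuration $t^0$ and a number $\rho>0$, depending only on $p$ and $l$, such that the $T_\sigma(t)$ span $\mathcal P$ whenever $\max_j|t_j-t_j^0|\le\rho$.*

For such $t$, let $a_\sigma(t)\in\mathbb R$ and $\mathbf a_\sigma(t)\in\mathbb R^p$ be the minimum norm solutions of
$$\sum_\sigma a_\sigma T_\sigma=\beta_1^k,\qquad\sum_\sigma\mathbf a_\sigma T_\sigma=-2\beta_1^k\,\Lambda e_1,\tag{3.6}$$
where $e_1,\dots,e_p$ are the unit vectors. These are identities between polynomials, so the solutions involve no unknown parameter.

Given $x$, put $x^*=x_1-ht_1^0$ and $t_j=(x_j-x^*)/h$. Let $\mathcal F_h$ be the event $\max_j|t_j-t_j^0|\le\rho$, and define
$$U^*=h^{-k}\sum_\sigma a_\sigma Y_\sigma,\qquad V^*=h^{-k-2}\sum_\sigma\mathbf a_\sigma Y_\sigma,\qquad\hat\gamma^*=\frac{\sum_{x_i\in\mathcal F_h}V_i^*}{\sum_{x_i\in\mathcal F_h}U_i^*},$$
with $\hat\gamma^*=0$ if the denominator vanishes. We obtain $\hat\beta^*$ from $\hat\gamma^*$ as in Section 3.1, estimating the sign with a fixed small bandwidth.

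**Theorem 3.2.** *Assume (2.2) and $l\ge2\kappa$. Put $\Delta=2(k+2)+p(l_0-1)$ and $h=n^{-1/(2q-4+\Delta)}$. Then*
$$\sup_{\mathcal B\times\mathcal G}\big(\mathbb E|\hat\beta^*-\beta|^2\big)^{1/2}\le Cn^{-1/2+\delta_l},\qquad\delta_l=\frac{\Delta}{4(q-2)+2\Delta}\le(p+1)\,l\,2^{-l/\kappa}.$$

### 3.3. A lower bound

**Theorem 3.3.** *Under (2.2), for every $l$,*
$$\inf_{\bar\beta}\sup_{\mathcal B\times\mathcal G}\big(\mathbb E|\bar\beta-\beta|^2\big)^{1/2}\ge c\,n^{-1/2+4^{-l}/10},$$
*where the infimum runs over all estimators.*

**Remark 3.1.** Every rate $n^{-a}$ with $a<1/2$ is thus attainable with a fixed group size. For fixed $p$, the smallest sufficient size is of exact order $\log\{1/(1-2a)\}$ as $a\to1/2$. We do not determine the minimax exponent for a given $l\ge6$. We have also not optimized the constructions or studied their finite-sample behavior. For $p=1$, the exponents guaranteed above are about $0.14$, $0.24$, $0.42$ and $0.49$ at $l=6$, $40$, $64$ and $96$.

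## Appendix

**Proof of Lemma 2.2.** Let $\bar s$ be the mean of $s_1,s_2,s_3$ and $f(s)=\Phi(z_A+\beta_1(s-\bar s))$. Each derivative of $f$ is bounded uniformly in $b$. For $j\in A$, we have $\mathbb E[y_j|x,b]=f(s_j)+O(h^4)$. The nodes are at least $h$ apart, so this error contributes $O(h^2)$ to first and second divided differences. Taylor expansion gives
$$f[jm]=f'(\bar s)+f''(\bar s)\Big(\frac{s_j+s_m}2-\bar s\Big)+O(h^2),$$
$$2f[123]=f''(\bar s)+\frac{f'''(\bar s)}3\sum_{j\in A}(s_j-\bar s)+O(h^2).$$
The linear term averages to zero over the three pairs in the first line, and vanishes in the second. Hence
$$\mathbb E[P_A|x,b]=\beta_1\phi(z_A)+O(h^2),\qquad\mathbb E[Q_A|x,b]=\beta_1^2\phi'(z_A)+O(h^2),$$
and the same holds for $B$. Lemma 2.1 yields the formula for $U$. Together with (2.4), it also yields
$$\mathbb E[V|x,b]=\beta_1^3(z_B-z_A)\phi(z_A)\phi(z_B)+O(h^2).$$
Since $\beta_1(z_B-z_A)=d'\gamma$, (2.5) follows. ∎

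**Proof of Theorem 2.1.** If $|b|\le M$, then $z_A$ and $z_B$ are bounded. For small $h$, Lemma 2.2 and $G\in\mathcal G$ therefore give $\mathbb E[U|x]\ge c$ and $\operatorname{sign}(\beta_1)\mathbb E[P_A|x]\ge c$ on $\mathcal E_h$. With $g_h=\mathbb E[Vd|\mathcal E_h]$, we obtain from (2.5) and (2.6)
$$H_h\succeq cI,\qquad\operatorname{sign}(\beta_1)\,\mathbb E[P_A|\mathcal E_h]\ge c,\qquad g_h-H_h\gamma=O(h^2).\tag{A.1}$$

Let $(\tilde\beta,\tilde G)$ produce the same law, and hence the same $g_h$ and $H_h$. As (2.5) is uniform in $b$, we also have $g_h-H_h\tilde\beta_1\tilde\beta=O(h^2)$. Letting $h\to0$ gives $\tilde\beta_1\tilde\beta=\beta_1\beta$, so $\tilde\beta=\pm\beta$. If $\tilde\beta=-\beta$, Lemma 2.2 gives $\operatorname{sign}(\beta_1)\mathbb E[P_A|\mathcal E_h]\le Ch^2$, contrary to (A.1).

Now assume (2.2). For fixed $(x_1,x_4)$, the section of $\mathcal E_h$ has volume at most $C(h^2h^{8(p-1)})^2=Ch^{16p-12}$. For small $h$ and $(x_1,x_4)\in[-1/2,1/2]^{2p}$, its volume is at least $ch^{16p-12}$. This gives the order of $\pi_h$. It also shows that the density of $(x_1,x_4)$ given $\mathcal E_h$ is bounded below on $[-1/2,1/2]^{2p}$. Since $d=x_4-x_1+O(h)$, (2.6) follows. ∎

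Theorem 2.2 requires two lemmas. Both use the fact that functions $e^{g(b)}$, for distinct real polynomials $g$ with $g(0)=0$, are linearly independent over the rational functions. This is seen by comparing their growth as $b\to\infty$.

**Lemma A.1.** *For distinct reals $a_1,\dots,a_\nu$, the functions $\Phi(b+a_\iota)$ are algebraically independent over the field $\mathbb K=\mathbb C(b,e^{-b^2/2},e^{a_1b},\dots,e^{a_\nu b})$.*

*Proof.* We use Ostrowski's theorem [16]. Let $\mathbb K\supset\mathbb C$ be a field of meromorphic functions closed under differentiation. If finitely many functions with derivatives in $\mathbb K$ are algebraically dependent over $\mathbb K$, then a nontrivial linear combination of them with constant coefficients lies in $\mathbb K$.

Suppose, then, that $f=\sum c_\iota\Phi(b+a_\iota)\in\mathbb K$ with $c_1\ne0$. We follow Liouville's classical argument. Let $\omega_1,\dots,\omega_m$ be a basis of the additive group generated by the $a_\iota$. The functions $e^{-b^2/2},e^{\omega_1b},\dots,e^{\omega_mb}$ are algebraically independent over $\mathbb C(b)$ and generate $\mathbb K$ over it. So $\mathbb K$ embeds in the field of iterated formal Laurent series in these functions, with coefficients in $\mathbb C(b)$. Termwise differentiation is a derivation of that field. It agrees with $d/db$ on the generators, hence on $\mathbb K$.

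The coefficient $g\in\mathbb C(b)$ of $e^{-b^2/2-a_1b}$ in $f$ therefore satisfies
$$g'-(b+a_1)g=c_1\phi(a_1)\ne0.$$
If $g$ has a pole, so has the left side. If $g$ is a polynomial, the left side is zero or has positive degree. Both cases are impossible. ∎

Call a polynomial with constant coefficients in the divided differences $F[S]$ *admissible of weight $\omega$* if

- in each of its monomials the numbers $|S|-1$ add up to $\omega$, and
- for distinct nodes it is multi-affine in the values $F_j$.

Given such an expression $w$, let $w(u,b)$ be its value for $F=\Phi(\cdot+b)$ at nodes $u=(u_1,\dots,u_l)$. By the Hermite–Genocchi formula, a divided difference is the integral of a derivative over a simplex. So $w(u,b)$ extends to tied nodes, and it is bounded and Lipschitz in $u$, uniformly in $b$.

**Lemma A.2.** *Let $l\le5$ and $u^0\in\mathbb R^l$. There are $2^l$ admissible expressions $w_\alpha$ such that the functions $w_\alpha(u^0,\cdot)$ are linearly independent on every nondegenerate interval.*

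*Proof. Step 1: one cluster.* Consider indices $1,\dots,k$, where now $k\le5$. As their nodes merge, $F[S]$ tends to $F^{(|S|-1)}/(|S|-1)!$. An admissible $w$ thus has a limit $\bar w$, which is a polynomial in $F,F',F'',\dots$.

The table lists expressions $v$ that are homogeneous of degree $m$ in the values. For $F=\Phi$, the limit at the point $z$ is $\bar v=\phi(z)^m\,\Pi_v(z)$.

| $m$ | $v$ | used when | $\Pi_v(z)$ |
|---|---|---|---|
| 0 | $1$ | always | $1$ |
| 1 | $F[1\cdots j]$ | $2\le j\le k$ | a polynomial of degree $j-2$ |
| 2 | $F[12]F[34]$ | $k\ge4$ | $1$ |
| 2 | $F[12]F[345]$ | $k=5$ | $-z/2$ |
| 2 | $F[13]F[1234]-F[123]F[134]$ | $k\ge4$ | $-(z^2+2)/12$ |
| 2 | $F[13]F[12345]-F[123]F[1345]$ | $k=5$ | $(z^3+z)/24$ |
| 2 | $F[135]F[12345]-F[1235]F[1345]$ | $k=5$ | $-(z^4+z^2+4)/144$ |

The last three have the form $F[S\cap T]F[S\cup T]-F[S]F[T]$. A square $F_j^2$ can arise only for $j\in S\cap T$, and by (2.3) its coefficients in the two products are equal. So every $v$ is admissible. For fixed $m$, the $\Pi_v$ have distinct degrees.

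We use the usual lowering and raising operators on subsets,
$$L=\sum_{j\le k}\frac\partial{\partial F_j},\qquad R=\sum_{j\le k}\Big(F_j-F_j^2\frac\partial{\partial F_j}\Big).$$
On a multi-affine monomial, $L$ deletes one factor in all possible ways, and $R$ inserts one new factor in all possible ways. The derivation $\sum F_j^2\partial/\partial F_j$ maps $F[S]$ to $(F^2)[S]$. By Leibniz' rule, the latter is a polynomial in divided differences of the same weight. Hence $R$ preserves admissibility.

On multi-affine forms of degree $m$, we have $LR-RL=(k-2m)I$. Also $Lv=0$ for every $v$ in the table. By induction,
$$LR^jv=j(k-2m-j+1)R^{j-1}v.\tag{A.2}$$
We take the expressions $R^jv$ with $0\le j\le k-2m$. For $k=1,\dots,5$, their numbers are
$$2,\qquad3+1,\qquad4+2\cdot2,\qquad5+3\cdot3+2,\qquad6+4\cdot4+5\cdot2,$$
which is $2^k$ in each case. Since $L$ differentiates with respect to a constant added to $F$, we have $\overline{Lw}=\partial\bar w/\partial F$.

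*Step 2: several clusters.* Let $a_1,\dots,a_\nu$ be the distinct coordinates of $u^0$, with multiplicities $k_1,\dots,k_\nu$. Let the $w_\alpha$ be the $2^l$ products $\prod_\iota R^{j_\iota}v_\iota$, with one factor from each cluster.

Suppose that the $w_\alpha(u^0,\cdot)$ satisfy a nontrivial linear relation on an interval, and hence, by analyticity, on $\mathbb R$. All derivatives of $\Phi(b+a_\iota)$ lie in $\mathbb K$. By Lemma A.1, the relation persists when the $\Phi(b+a_\iota)$ are replaced by indeterminates.

Among the terms with nonzero coefficients, choose a vector $(j_\iota)$ with the largest sum. Differentiate $j_\iota$ times with respect to the $\iota$th indeterminate, for each $\iota$. By (A.2), terms with any other vector vanish, and those with this vector become nonzero multiples of
$$\prod_\iota\phi(b+a_\iota)^{m_\iota}\,\Pi_{v_\iota}(b+a_\iota).\tag{A.3}$$
It remains to show that the functions (A.3) are linearly independent.

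Their exponential factors are proportional to $\exp(-\frac12b^2\sum m_\iota-b\sum m_\iota a_\iota)$. Since $2m_\iota\le k_\iota$ and $\sum k_\iota\le5$, we have $\sum m_\iota\le2$, and at most one vector $(m_\iota)$ has sum $2$. The vectors with sum $1$ are distinguished by the $a_\iota$. So distinct vectors $(m_\iota)$ give distinct exponents, and we may fix $(m_\iota)$.

At most one cluster has $k_\iota\ge3$. In every other cluster, $m_\iota$ determines $v_\iota$ and $\Pi_{v_\iota}$ is constant. The remaining polynomials have distinct degrees and are therefore independent. ∎

**Proof of Theorem 2.2.** The vectors $u=(x_j'\beta)_{j\le l}$ lie in a compact set. Fix $u^0$ in this set. Let $w$ be the vector of the expressions from Lemma A.2, with weights $\omega_\alpha$. The matrix
$$\Gamma(u)=\int_Jw(u,b)w(u,b)'\,db$$
has a bounded inverse in a neighborhood of $u^0$. Put $D_\theta=\operatorname{diag}(\theta^{-\omega_\alpha})$. For $u$ near $u^0$, $\theta$ near $1$ and any probability measure $G_0$, define
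$$g(b)=1_J(b)\,w(\theta u,b)'\,\Gamma(\theta u)^{-1}\int\big[D_\theta w(u,a)-w(\theta u,a)\big]\,G_0(da).$$
Then $|g|\le C_0|\theta-1|$, with $C_0$ independent of $G_0$ and of $u$ near $u^0$. The signed measure $G_1(db)=G_0(db)+g(b)\,db$ satisfies
$$\theta^{\omega_\alpha}\int w_\alpha(\theta u,b)\,G_1(db)=\int w_\alpha(u,b)\,G_0(db)\quad\text{for all }\alpha.\tag{A.4}$$

Suppose first that the $u_j$ are distinct. Let $f_\alpha$ be $w_\alpha$ at nodes $u$, viewed as a multi-affine polynomial in the values. At nodes $\theta u$, the same expression is the polynomial $\theta^{-\omega_\alpha}f_\alpha$. So (A.4) states that
$$\int f\big((\Phi(\theta u_j+b))_j\big)\,G_1(db)=\int f\big((\Phi(u_j+b))_j\big)\,G_0(db)\tag{A.5}$$
for $f=f_\alpha$. These $2^l$ polynomials are linearly independent, because $\Gamma(u)$ is invertible. Hence (A.5) holds for every multi-affine $f$. For fixed $f$ and $G_0$, both sides are continuous in $u$, so (A.5) also holds at tied nodes.

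Now take $G_0=G(\cdot|x)$ and $G_\theta(\cdot|x)=G_1$. The case $f=1$ shows that $G_1$ has mass one, and $G_1\ge0$ once $C_0|\theta-1|\le\tau$. Every function on $\{0,1\}^l$ is the restriction of a multi-affine polynomial. So Lemma 2.1 and (A.5) show that the two conditional laws of $y$ coincide.

Finitely many such neighborhoods cover the compact set. Assigning each $u$ to the first one that contains it gives a measurable kernel $G_\theta$ for all $\theta$ close enough to $1$. ∎

**Proof of Theorem 3.1.** Let $\hat H$ and $\hat g$ be the two sums in the definition of $\hat\gamma$, divided by $n\pi_h$. They are unbiased for $H_h$ and $g_h$. On $\mathcal E_h$, we have $|P_A|\le C/h$, $|U|\le C/h^2$ and $|V|\le C/h^3$. With (A.1), this gives
$$\mathbb E\|\hat H-H_h\|^2\le\frac C{n\pi_hh^4},\qquad\mathbb E|\hat g-\hat H\gamma|^2\le Ch^4+\frac C{n\pi_hh^6}.$$
By (A.1) and Chebyshev's inequality, outside an event of probability at most $C/(n\pi_hh^4)$ the estimated sign is correct and $\|\hat H^{-1}\|\le C$. In that case,
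$$|\hat\beta_1\hat\beta-\gamma|\le2|\hat\gamma-\gamma|\le C|\hat g-\hat H\gamma|.$$
Moreover, $\beta=\operatorname{sign}(\beta_1)\gamma/\sqrt{\gamma_1}$, and $\gamma\mapsto\gamma/\sqrt{\gamma_1}$ is Lipschitz on $\{\gamma_1\ge M^{-2},\ |\gamma|\le M^2\}$. On the exceptional event we use $|\hat\beta-\beta|\le2M$. This proves (3.1).

For (3.2), we first show that the eigenvalues of $h^6\Omega_h$ lie in $[c,C]$. The upper bound follows from the bounds on $U$ and $V$. The statistic $h^3V$ is a bilinear form in the two triples of responses. Its coefficients are continuous in the gaps $(s_j-s_m)/h$, which range over a compact set. The form is never zero, since $P_A$ and $Q_A$ are linearly independent linear forms and $P_B\ne0$. Hence $|h^3V|\ge c$ for some outcome in $\{0,1\}^6$. Every outcome has probability at least $c$ given $x$, since $G\in\mathcal G$, and $h^3U=O(h)$. The lower bound now follows from (2.6).

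The vectors $Z_i=h^31\{x_i\in\mathcal E_h\}(V_i-U_id_i'\gamma)d_i$ are i.i.d. and bounded. Their mean is $O(\pi_hh^5)$ and their second moment matrix is $\pi_hh^6\Omega_h$. Since $n\pi_h\to\infty$ and $n\pi_hh^{10}\to0$, Lindeberg's theorem gives
$$(n\pi_hh^6\Omega_h)^{-1/2}\sum_iZ_i\to\mathcal N_p(0,I).$$
When $\hat H$ is invertible, $\sum_iZ_i=n\pi_hh^3\hat H(\hat\gamma-\gamma)$. Finally, $H_h\hat H^{-1}\to I$ in probability, and $\Omega_h$ has a bounded condition number. This proves (3.2). ∎

**Proof of Lemma 3.1.** Let $(v_\iota,o_\iota)$, $1\le\iota\le D$, run through the pairs $(e_j,0)$, $1\le j\le p$, and $(e_j,e_m)$, $1\le j\le m\le p$. The vectors
$$f_\iota=(v_\iota,\ v_\iota o_\iota'+o_\iota v_\iota')$$
form a basis of $\mathbb V$, and
$$\psi(o_\iota\pm\lambda v_\iota)=\psi(o_\iota)+\lambda^2(0,v_\iota v_\iota')\pm\lambda f_\iota.$$
Identify $\mu$ with a pair $(\iota,m)$, where $1\le\iota\le D$ and $1\le m\le r$. Put
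$$t_{(\mu,\epsilon,0)}=o_\iota+\epsilon2^{-m}v_\iota,\qquad t_{(\mu,\epsilon,\nu)}=t_{(\mu,\epsilon,0)}+\eta e_\nu\quad(\nu\ge1).$$
As $\eta\to0$, $\eta^{-k}T_\sigma(t)$ converges to the Taylor polynomial of
$$\Big(\prod_\mu\beta_{\nu_\mu}\Big)e^{\langle\xi,\zeta\rangle},\qquad\zeta=\zeta_0+\sum_{\iota=1}^D\Big(\sum_{m=1}^r\epsilon_{(\iota,m)}2^{-m}\Big)f_\iota,$$
where $\zeta_0$ does not depend on $\sigma$.

As the $\nu_\mu$ vary, the first factor runs through all monomials of degree $k$. As the signs vary, each inner sum takes $q$ distinct values, so $\zeta$ runs through a product grid of $q^D$ points.

Any linear functional on Taylor polynomials of degree less than $q$ has the form $\Pi(\partial_\xi)|_{\xi=0}$, for a polynomial $\Pi$ of degree less than $q$. It maps $e^{\langle\xi,\zeta\rangle}$ to $\Pi(\zeta)$. If it vanishes for every $\zeta$ in the grid, then $\Pi=0$. The limits therefore span $\mathcal P$.

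Spanning is an open condition. So the $T_\sigma(t)$ span $\mathcal P$ for some small $\eta>0$, which defines $t^0$, and then also for all $t$ near $t^0$. ∎

**Proof of Theorem 3.2.** The minimum norm solutions of (3.6) are continuous on the compact set in Lemma 3.1, and hence bounded. On that set, for $|\beta|\le M$,
$$|K_\sigma-T_\sigma|\le C|\xi|^qe^{C|\xi|}.$$
For the value (3.4) and $h\le1$, we have $|\xi|\le Ch(1+|z|)$ and $-2\Lambda e_1=h^2\gamma$. The function $\phi(z)^k(1+|z|)^qe^{C|z|}$ is bounded. So (3.5) and (3.6) give, uniformly in $x\in\mathcal F_h$ and $b\in\mathbb R$,
$$\mathbb E[U^*|x,b]=\beta_1^k\phi(z)^k+O(h^q),\qquad\mathbb E[V^*-\gamma U^*\mid x,b]=O(h^{q-2}).$$
As $(\beta,G)\in\mathcal B\times\mathcal G$, it follows that $|\mathbb E[U^*|\mathcal F_h]|\ge c$ for small $h$. Also $|U^*|+|V^*|\le Ch^{-k-2}$, and (2.2) gives $\mathbb P(\mathcal F_h)\ge ch^{p(l_0-1)}$.

Divide the numerator and the denominator of $\hat\gamma^*$ by $n\mathbb P(\mathcal F_h)$. Both then have variance at most $C/(nh^\Delta)$. The denominator is thus bounded away from zero outside an event of probability at most $C/(nh^\Delta)$. By (A.1) at a fixed bandwidth, the estimated sign is wrong with probability at most $C/n$. The argument for (3.1) now gives
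$$\mathbb E|\hat\beta^*-\beta|^2\le C\Big(h^{2(q-2)}+\frac1{nh^\Delta}\Big).$$
The stated $h$ yields the rate for large $n$. The remaining $n$ are covered by enlarging $C$.

Finally, $l\ge4k$ and $l\ge16$ imply $\Delta\le(p+1)l$, while $q\ge4$ implies $4(q-2)\ge2q\ge2^{l/\kappa}$. This gives the bound on $\delta_l$. ∎

**Proof of Theorem 3.3.** Put $N=2^l$ and $J=[-1,1]$. Let $w(u,b)$ now be the vector of the $N$ products $\prod_{j\in S}\Phi(u_j+b)$, $S\subset\{1,\dots,l\}$. Let $\lambda(u)$ be the smallest eigenvalue of $\Gamma(u)=\int_Jww'\,db$. We first show that, for $0<\epsilon\le1$,
$$\operatorname{Leb}\{u\in[-2,2]^l:\lambda(u)\le\epsilon\}\le C\epsilon^\alpha,\qquad\alpha=\frac1{2N^2}.\tag{A.6}$$

*Step 1: the Wronskian.* Let $W(u)$ be the Wronskian of the components of $w(u,\cdot)$ at $b=0$. For distinct $u_j$, these analytic functions are linearly independent by Lemma A.1. Their Wronskian at $b$ is $W(u_1+b,\dots,u_l+b)$, so $W\not\equiv0$.

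Consider the polynomial ring in indeterminates $u_j,X_j,F_j$, with the derivation
$$\partial u_j=1,\qquad\partial X_j=-u_jX_j,\qquad\partial F_j=X_j.$$
Then $W$ is the value of $\det(\partial^m\prod_{j\in S}F_j)_{0\le m<N,\,S}$ at $X_j=\phi(u_j)$, $F_j=\Phi(u_j)$. This determinant has three properties:

- It does not involve $F_j$. Indeed, adding a constant to $F_j$ commutes with $\partial$ and acts on the columns by a unitriangular matrix.
- It is homogeneous of degree $N/2$ in each pair $(X_j,F_j)$, since $\partial$ preserves this degree.
- It has degree at most $\sum_{m<N}m\le N^2/2$ in $u$, since $\partial$ raises this degree by at most one.

Hence
$$W(u)=\Pi(u)\prod_j\phi(u_j)^{N/2}$$
for a nonzero polynomial $\Pi$ of degree at most $N^2/2$.

*Step 2: proof of (A.6).* Let $a$ be a unit eigenvector for $\lambda(u)$, and let $f=a'w(u,\cdot)$. Then $\|f\|_{L^2(J)}^2=\lambda(u)$, and the Sobolev norm $\|f\|_{H^{2N}(J)}$ is at most $C$. The interpolation inequality $\|f\|_{H^N}^2\le C\|f\|_{L^2}\|f\|_{H^{2N}}$ and Sobolev's embedding give $|f^{(m)}(0)|\le C\lambda(u)^{1/4}$ for $m<N$.

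The Wronski matrix thus has bounded entries and a singular value of at most $C\lambda(u)^{1/4}$. Therefore $|\Pi(u)|\le C\lambda(u)^{1/4}$ on $[-2,2]^l$.

The Remez inequality of Brudnyi and Ganzburg [4] states that, for a polynomial $\Pi$ of degree at most $m$, a convex body $K\subset\mathbb R^l$ and a set $E\subset K$ of positive measure,
$$\sup_K|\Pi|\le\big(4l\operatorname{Leb}(K)/\operatorname{Leb}(E)\big)^m\sup_E|\Pi|.$$
With $m=N^2/2$ and $E$ the set in (A.6), this proves (A.6).

*Step 3: two hypotheses.* Take $\beta=e_1$ and let $G$ be uniform on $J$. Then $u=(s_1,\dots,s_l)$ has a bounded density. Let $\theta=1+\eta$ with $\eta=n^{-1/(2+\alpha)}$. If $\lambda(\theta u)\ge C_1\eta$, put
$$g(b)=1_J(b)\,w(\theta u,b)'\,\Gamma(\theta u)^{-1}\int\big[w(u,a)-w(\theta u,a)\big]\,G(da).$$
Otherwise put $g=0$. For $C_1$ large enough, $|g|\le1/2$. Also $\int g=0$, because $w$ has the constant $1$ as a component. Thus $G_\theta(db|x)=G(db)+g(b)\,db$ belongs to $\mathcal G$, and $\theta\beta\in\mathcal B$.

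When $\lambda(\theta u)\ge C_1\eta$, Lemma 2.1 shows that $(\theta\beta,G_\theta)$ and $(\beta,G)$ give the same conditional law of $y$. For the other $x$, the outcome probabilities are bounded below and differ by $O(\eta)$. By (A.6), the chi-square divergence for one group is at most $C\eta^{2+\alpha}=C/n$. The divergence for $n$ groups is therefore bounded.

Le Cam's two-point inequality now bounds the minimax risk from below by $c\eta$. Since
$$\frac1{2+\alpha}\le\frac12-\frac\alpha5=\frac12-\frac{4^{-l}}{10},$$
the proof is complete. ∎
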